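\documentclass[letterpaper, 11pt, reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\noi}{\noindent}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\dl}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\kappa}
\newcommand{\ld}{\lambda}
\newcommand{\Ld}{\Lambda}
\newcommand{\s}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
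\newcommand{\ges}{\gtrsim}
\newcommand{\jb}[1]{\langle #1 \rangle}
\newcommand{\tQ}{\widetilde Q}
\newcommand{\tZ}{\widetilde Z}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\baselineskip = 14pt

\title[ILW and elasticity of soliton collisions]
{Intermediate long wave equation\\ and elasticity of soliton collisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q35, 35C08, 37K10, 37K40, 76B55}
\keywords{intermediate long wave equation; Benjamin-Ono equation; fractional KdV equation;
inelastic collision; Calogero-Moser system}

\begin{abstract}
We study collisions of solitary waves for KdV-type equations whose dispersion is $|D|^\al$,
$1\le\al<2$, plus a smoothing convolution operator. We show that, in this class, only the
intermediate long wave equation (ILW) and the Benjamin-Ono equation (BO) have elastic collisions.
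(i)~For every other equation in the class, we construct a solution on the real line which is a pure
sum of three solitary waves as $t\to-\infty$ and leaves the collision with different amplitudes.
This applies to ILW with two distinct depth parameters and to the fractional KdV equations with
$1<\al<2$.
(ii)~On both the real line and the circle, we prove that concentrated solitary waves move as
Newtonian particles whose pair potential is given by the kernel of the dispersion. For ILW, the
resulting dynamics of Dirac masses is the hyperbolic Calogero-Moser system on the line and the
elliptic one on the circle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\M=\R$ or $\T=\R/\Z$. The intermediate long wave equation (ILW) of depth $0<\dl<\infty$ reads
\begin{align}
\dt u-\mathcal G_\dl\dx^2u=\dx(u^2),\qquad (t,x)\in\R\times\M,
\label{ILW}
\end{align}
where $\mathcal G_\dl\dx$ is the Fourier multiplier with symbol $\xi\coth(\dl\xi)-\dl^{-1}$. The case
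$\dl=\infty$ is the Benjamin-Ono equation (BO). Both equations model long internal waves
\cite{Jo,KKD}, and both are completely integrable. The most visible sign of integrability is that
their solitary waves collide elastically: in the explicit multi-soliton solutions \cite{CLP,JE,Mat},
every wave recovers its shape and speed after the interaction.

In \cite{CFLOP}, Chapouto, Forlano, Li, Oh, and Pilod treated ILW as a smoothing perturbation of BO
and obtained a priori bounds in $H^s$ for $-\frac12<s<0$. They also proved ill-posedness for
$s<-\frac12$, using that a solitary wave of speed $c\to\infty$ concentrates to $-2\pi$ times a Dirac
mass. Since then, Gassot and Laurens \cite{GL} have proved well-posedness on the circle for
$s>-\frac12$, and Harrop-Griffiths, Killip, and Vi\c san \cite{HKV} have obtained time-independent
bounds.

We address two questions suggested by \cite{CFLOP}. First, the perturbative arguments in
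\cite{CFLOP,GL} do not distinguish ILW from other smoothing perturbations of BO. The main example is
the model with two depth parameters derived in \cite{KKD}:
\begin{align}
\dt u-a_1\mathcal G_{\dl_1}\dx^2u-a_2\mathcal G_{\dl_2}\dx^2u=\dx(u^2),
\label{ILW2}
\end{align}
where $a_1,a_2>0$ and, after rescaling, $a_1+a_2=1$. This equation is believed to be non-integrable
when $\dl_1\ne\dl_2$; see \cite[Remark~1.3]{CFLOP}. Does any property of the \emph{dynamics} single
out ILW? Second, the ill-posedness at a Dirac mass comes from a divergent translation. What is the
dynamics of several Dirac masses once this translation is removed?

We answer both questions in a class which also contains the fractional KdV equations. Throughout the
paper, $1\le\al<2$, $\be=1+\al$, and $k$ is a real, even, smooth function on $\R$ with
$|k^{(m)}(x)|\les_m\jb{x}^{-\be-m}$ for all $m\ge0$. We consider real-valued solutions to
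\begin{align}
\dt u=\dx\big(|D|^\al u+k*u+u^2\big).
\label{EQ}
\end{align}
Data in $H^\infty(\M)$ give rise to unique global smooth solutions, depending continuously on the
data; see \cite{ABFS,MV}. Away from the diagonal, the kernel of $|D|^\al+k*$ is $-V(x-y)$, where
\begin{align}
V(x)=\kk_\al|x|^{-\be}-k(x)
\label{V}
\end{align}
and $\kk_\al>0$ is defined by $|\xi|^\al=\kk_\al\int_\R(1-\cos\xi x)|x|^{-\be}dx$. We have
\begin{align}
\xi\coth(\dl\xi)-\dl^{-1}=\int_\R V_\dl(x)(1-\cos\xi x)\,dx,\qquad
V_\dl(x)=\frac{\pi}{4\dl^2\sinh^2(\frac{\pi x}{2\dl})}.
\label{Vdl}
\end{align}
Thus, in a moving frame, ILW is \eqref{EQ} with $\al=1$ and $V=V_\dl$, while BO corresponds to
$V_\infty(x)=(\pi x^2)^{-1}$. For \eqref{ILW2}, we have $V=a_1V_{\dl_1}+a_2V_{\dl_2}$. If
$\dl_1<\dl_2$, then $V/V_{\dl_2}\to a_2\in(0,1)$ at infinity, so $V$ is not of the form $V_\dl$.

Let $Q$ be the even ground state of $|D|^\al Q+Q=Q^2$, and let $Q_c(x)=cQ(c^{1/\al}x)$. On $\T$, the
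same symbol denotes the periodization. When $\M=\R$ and $c$ is large, \eqref{EQ} has a solitary wave
$-\Phi_c(x-ct)$ with $\Phi_c$ even and close to $Q_c$; see Section~\ref{SEC:2}. We set
\begin{align*}
\om=c^{\frac{\al-1}{2\al}}\qquad\text{and}\qquad
\|f\|_{(c)}^2=c^{\frac2\al-2}\Big(c\|f\|_{L^2}^2+\big\||D|^{\frac\al2}f\big\|_{L^2}^2\Big).
\end{align*}
This is the energy norm, normalized so that $\|Q_{c+\om p}-Q_{c+\om q}\|_{(c)}\sim|p-q|$ for bounded
$p,q$ and large $c$. Note that $\om=1$ when $\al=1$.

\begin{theorem}\label{THM:1}
Let $\M=\R$, and suppose that \eqref{EQ} is neither ILW nor BO, namely, $(\al,V)\ne(1,V_\dl)$ for all
$0<\dl\le\infty$. Then, there exist $\kk_0>0$ and numbers $p_1^->p_2^->p_3^-$ and
$p_1^+<p_2^+<p_3^+$ with
\[
\{p_1^-,p_2^-,p_3^-\}\ne\{p_1^+,p_2^+,p_3^+\}
\]
such that, for every sufficiently large $c$, there is a solution
$u_c\in L^\infty(\R;H^{\frac\al2}(\R))$ to \eqref{EQ} with the following properties. Here,
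$y_1<y_2<y_3$ are functions of $t$ and $c$ whose mutual distances tend to $\infty$ as
$t\to\pm\infty$.

\smallskip
\noi
{\rm(i) (pure incoming state).} We have
\[
\lim_{t\to-\infty}\Big\|u_c(t)+\sum_{j=1}^3\Phi_{c+\om p_j^-}(\cdot-y_j(t))\Big\|_{(c)}=0.
\]

\noi
{\rm(ii) (inelastic collision).} We have
\[
\lim_{c\to\infty}\limsup_{t\to+\infty}
\Big\|u_c(t)+\sum_{j=1}^3\Phi_{c+\om p_j^+}(\cdot-y_j(t))\Big\|_{(c)}=0.
\]
Moreover, the incoming waves do not re-emerge:
\begin{align}
\liminf_{t\to+\infty}\inf_{z\in\R^3}
\Big\|u_c(t)+\sum_{j=1}^3\Phi_{c+\om p_j^-}(\cdot-z_j)\Big\|_{(c)}\ge\kk_0.
\label{defect}
\end{align}
\end{theorem}

There is no smallness or genericity assumption on $k$. In particular, Theorem~\ref{THM:1} applies to
\eqref{ILW2} whenever $\dl_1\ne\dl_2$, and to the fractional KdV equation ($k=0$) for every
$1<\al<2$.

The proof rests on a description of the whole interaction, which also answers the second question.
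Let $V_\R=V$ and $V_\T=\sum_{n\in\Z}V(\cdot+n)$, and consider $N$ particles on $\M$ obeying
\begin{align}
\ddot X_j=F_j(X):=-\gamma\sum_{i\ne j}V_\M'(X_j-X_i),\qquad
\gamma=\frac{2\al}{2\al-1}\int_\R Q\,dx.
\label{Newton}
\end{align}
This system conserves $H(X,\dot X)$, where
\[
H(X,p)=\frac12|p|^2+\gamma\sum_{i<j}V_\M(X_i-X_j).
\]
Hence, its solutions are global, with bounded velocities and with mutual distances bounded from
below. When $\M=\R$, we say that $X$ \emph{scatters} if the limits
$p^\pm=\lim_{\tau\to\pm\infty}\dot X(\tau)$ exist and each has pairwise distinct components.

\begin{theorem}\label{THM:2}
Let $\M=\R$ or $\T$, and let $X$ solve \eqref{Newton}. Let $u_c$ be smooth solutions to \eqref{EQ}
such that
\[
\lim_{c\to\infty}\Big\|u_c(0)+\sum_{j=1}^NQ_{c+\om\dot X_j(0)}(\cdot-X_j(0))\Big\|_{(c)}=0.
\]

\noi
{\rm(i) (particle dynamics).} Given $T>0$, there are functions $Y_j$, depending on $c$ and converging
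to $X_j$ uniformly on $[-T,T]$, such that
\begin{align}
\lim_{c\to\infty}\sup_{|\om t|< T}
\Big\|u_c(t,\cdot+ct)+\sum_{j=1}^NQ_{c+\om\dot X_j(\om t)}(\cdot-Y_j(\om t))\Big\|_{(c)}=0.
\label{conv}
\end{align}
In particular, if $\al=1$, then $u_c(t,\cdot+ct)$ converges to the sum of Dirac masses
$-2\pi\sum_j\boldsymbol{\dl}_{X_j(t)}$ in $C([-T,T];H^s(\M))$ for every $s<-\frac12$.

\smallskip
\noi
{\rm(ii) (global-in-time description).} If $\M=\R$ and $X$ scatters, then \eqref{conv} holds with
$T=\infty$, for functions $Y_j$ converging to $X_j$ locally uniformly.
\end{theorem}

When $\al=1$, we have $Q(x)=2(1+x^2)^{-1}$ and $\gamma=4\pi$. For ILW on $\R$, \eqref{Newton} is
therefore the hyperbolic Calogero-Moser system. On $\T$, the potential $\pi V_\T$ differs by a
constant from the Weierstrass function with periods $1$ and $2i\dl$, and \eqref{Newton} is the
elliptic Calogero-Moser system. These systems are integrable \cite{Cal1,Mos}. In particular, for ILW
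and BO on $\R$, the vector $p^+$ is always a permutation of $p^-$.

Let us compare with earlier work. Inelasticity of soliton collisions was first proved by Martel and
Merle \cite{MM1,MM2} for the quartic KdV equation. Mu\~noz \cite{Mu} extended their analysis to
general nonlinearities and found that the integrable ones are the only exceptions;
Theorem~\ref{THM:1} is a counterpart in which the dispersion varies. For nonlocal dispersion,
stability of well-separated solitary waves and existence of multi-solitons in one time direction
are known; see \cite{KM,Ey,EV}. To our knowledge, no inelastic collision has previously been
established for an equation of the form \eqref{EQ}. On the algebraic side, Hone and Novikov \cite{HN}
singled out ILW and BO within a class of integro-differential equations by a formal symmetry
approach. The idea of treating nearly equal solitary waves as particles goes back to formal work of
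Gorshkov and Ostrovsky \cite{GO}. For BO, the complex poles of multi-solitons solve the rational
Calogero-Moser system exactly \cite{CLP}. An exact pole ansatz for the hyperbolic system appears in
\cite{BLL}, for a non-chiral variant of ILW.

We now outline the proofs, which do not use integrability. Conservation of energy bounds the square of
the radiation by the change in $H$, and, after averaging in time, the radiation enters the equations
for the particles only quadratically. This closes a Gronwall argument, as in the work of Colliander
and Jerrard \cite{CJ} on vortices. For infinite times, we use monotonicity of localized mass and
energy, following Martel, Merle, and Tsai \cite{MMT} and Martel \cite{Mar}; the compactness
construction of the incoming state also follows \cite{Mar}. Theorem~\ref{THM:1} is thereby reduced to
a question about three particles. When $\al=1$, we show that the change of $\sum_j\dot X_j^3$ in a
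fast collision is, to leading order, the Radon transform of a function whose vanishing is the
classical functional equation for the Calogero-Moser potentials (cf.~\cite{Cal2}). When $\al>1$, we
linearize around a symmetric collision, in the spirit of Yoshida \cite{Yo}.

\begin{remark}\rm
(i) The solution in Theorem~\ref{THM:1} is obtained as a weak limit of smooth solutions, and it
satisfies \eqref{EQ} in the sense of distributions. For uniqueness of such finite energy solutions
with given data, see \cite{MV} when $\al>1$ and \cite{FLZ} for \eqref{ILW2}. We do not need it here.

\smallskip
\noi
(ii) Three waves are needed in our argument, since two particles always exchange their velocities. We
make no claim on inelasticity of two-wave collisions, nor on a lower bound for the emitted radiation.

\smallskip
\noi
(iii) For $\al=1$, the limit of $u_c(0)$ in $H^s$, $s<-\frac12$, does not see $\dot X(0)$. Thus, by
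Theorem~\ref{THM:2}\,(i) with $N\ge2$, the ill-posedness in \cite{CFLOP} can not be removed by
translations. The limiting dynamics becomes deterministic once a velocity is attached to each Dirac
mass.
\end{remark}

\section{Notations}\label{SEC:2}

We use $A\les B$ and $A=O(B)$ for bounds whose constants are independent of $c$, and $o(\cdot)$ refers
to the limit $c\to\infty$. The real $L^2$-inner product is $\jb{\cdot,\cdot}$, and
\[
\|f\|^2=\jb{(1+|D|^\al)f,f},\qquad\|f\|_{H^\al}=\|(1+|D|^\al)f\|_{L^2}.
\]
We have $\|f\|_{L^4}\les\|f\|$ and $\|f\|_{L^\infty}\les\|f\|_{H^\al}$, uniformly on the line and on
large circles.

It is convenient to work with waves of unit size. Set
\[
L=c^{\frac1\al},\qquad\nu=L^{-\frac\be2},\qquad k_L=L^{-\be}k(\cdot/L),\qquad V_L=L^{-\be}V(\cdot/L),
\]
and define $v$ by $u(t,x)=-c\,v(cLt,L(x-ct))$. Denoting the new variables again by $(t,x)$, we see
that $v$ solves
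\begin{align}
\dt v=\dx(\Ld v-v^2),\qquad\Ld=1+|D|^\al+k_L*,
\label{veq}
\end{align}
on $\M_L=\R$ or $\R/L\Z$. Under this change of variables, $\|\cdot\|_{(c)}$ becomes
$\nu^{-1}\|\cdot\|$, the profile $Q_{c+\om p}$ becomes $Q_{1+\nu p}$, and $\om$ times the original time
becomes the slow time
\[
\tau=\nu t/L.
\]
Dots denote derivatives in $\tau$. The equation \eqref{veq} is invariant under $(t,x)\mapsto(-t,-x)$
and conserves
\[
P(v)=\frac12\int v^2dx\qquad\text{and}\qquad S(v)=\frac12\jb{\Ld v,v}-\frac13\int v^3dx.
\]
We write $S'(v)=\Ld v-v^2$ and $S''(v)=\Ld-2v$.

Periodic functions are also viewed as functions on $\R$. In both geometries, we then have
\begin{align}
\Ld f(x)=\Big(1+\int_\R k_L\Big)f(x)+\text{p.v.}\!\int_\R V_L(z)\big(f(x)-f(x-z)\big)dz,
\qquad|V_L^{(m)}(z)|\les_m|z|^{-\be-m}.
\label{kernel}
\end{align}
A function $f$ supported in $[-\frac L4,\frac L4]$ may be regarded as a function on $\M_L$. The
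contributions of $k_L$ and of the periodic images to $\Ld f$ are bounded pointwise by
$C(L+|x|)^{-\be}\|f\|_{L^1}$. Thus, identifying the circle with $[-\frac L2,\frac L2)$ and writing
$|D|_\R^\al$ for the operator on the line, we have
\begin{align}
\|\Ld f-(1+|D|_\R^\al)f\|_{L^2(\M_L)}\les L^{\frac12-\be}\|f\|_{L^1}\les L^{-\al}\|f\|_{L^2}.
\label{compare}
\end{align}
We often use that $L^{\frac12-\be}=L^{-\frac\al2}\nu=o(\nu)$.

\medskip

Next, we collect the facts that we need on the ground state. Frank and Lenzmann \cite{FL} proved that
$Q\in H^\infty(\R)$ is positive, that $|Q|+|Q'|\les\jb{x}^{-\be}$, and that $\LL=|D|^\al+1-2Q$ has
exactly one negative eigenvalue and kernel $\R Q'$. In particular, $\LL:H^\al\to L^2$ is invertible on
even functions. The even function $Z=\partial_cQ_c|_{c=1}\in H^\infty(\R)$ satisfies
\[
\LL Z=-Q,\qquad\mu:=\jb{Z,Q}=\Big(1-\frac1{2\al}\Big)M>0,\qquad\text{where } M=\int_\R Q=\int_\R Q^2.
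\]
Note that $\mu\gamma=M^2$. Since $\mu>0$, the standard stability lemma (see \cite{We}) yields $c_0>0$
such that
\begin{align}
\jb{\LL f,f}\ge c_0\|f\|^2-C\big(\jb{f,Q}^2+\jb{f,Q'}^2\big).
\label{coer0}
\end{align}

On the line, $\|k_L\|_{L^1}\les L^{-\al}$ and $\|k_L*Q\|_{L^2}\les L^{\frac12-\be}$. Hence, for bounded
$p$ and large $L$, the contraction principle gives a unique even function $\Psi_p$ in a fixed small
$H^\al$-ball around $Q$ such that $S'(\Psi_p)=-\nu p\Psi_p$. It belongs to $H^\infty(\R)$, and
\begin{align}
\|\Psi_p-Q-\nu pZ\|_{H^\al}=o(\nu).
\label{Psi}
\end{align}
The solution $\Psi_p(x-\nu pt)$ of \eqref{veq} is the rescaled form of the solitary wave with profile
$\Phi_{c+\om p}$.

\medskip

Lastly, we localize the conservation laws. Given a smooth weight $\phi(t,x)$, bounded together with
its derivatives, set
\[
P_\phi(v)=\frac12\int\phi v^2dx,\qquad S_\phi(v)=\frac12\jb{\phi v,\Ld v}-\frac13\int\phi v^3dx,
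\qquad A_\phi=[\dx\Ld,\phi].
\]
Since $\dx\Ld$ is skew-adjoint, $A_\phi$ is symmetric, and smooth solutions to \eqref{veq} satisfy
\begin{align}
\frac d{dt}P_\phi(v)&=-\frac12\jb{A_\phi v,v}+\frac23\int(\dx\phi)v^3dx+P_{\dt\phi}(v),
\label{fluxP}\\
\frac d{dt}S_\phi(v)&=-\frac12\big\langle A_\phi v-(\dx\phi)v^2,S'(v)\big\rangle+S_{\dt\phi}(v).
\label{fluxS}
\end{align}
Let $\Gamma=[\dx\Ld,x]$. It is the sum of $1+\be|D|^\al$ and the convolution with $-zk_L'(z)$, and the
latter has norm $O(L^{-\al})$ on $L^2$.

\begin{lemma}\label{LEM:comm}
Let $d\ge1$, and suppose that $\dx\phi=h_1^2-h_2^2$, where $|\dx^mh_i|\les_m d^{-\frac12-m}$. Then,
\[
A_\phi=h_1\Gamma h_1-h_2\Gamma h_2+\RR,\qquad\text{with }\ \|\RR f\|\les d^{-\be}\|f\|.
\]
Moreover, $\|[\Ld,h_i]f\|_{L^2}\les d^{-\frac\be2}\|f\|$.
\end{lemma}

\begin{proof}
Let $\mathcal K(z)$, $z=x-y$, be the distribution kernel of $\dx\Ld$. Then, $\Gamma$ has kernel
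$-z\mathcal K(z)$, and $\RR$ has kernel $-\mathcal K(z)B(x,y)$, where $B=B_1-B_2$ and
\begin{align*}
B_i&=\int_y^xh_i^2-zh_i(x)h_i(y)
=\Big[\int_y^xh_i^2-\frac z2\big(h_i(x)^2+h_i(y)^2\big)\Big]+\frac z2\big(h_i(x)-h_i(y)\big)^2.
\end{align*}
By the error formula for the trapezoidal rule, $B$ is $z^3$ times a smooth function, and
\[
|B|+d\,|(\dx+\partial_y)B|\les\min\big(|z/d|^3,|z/d|\big).
\]
Since $\be<3$, the distribution $z^3\mathcal K(z)$ is the locally integrable function $-z^3V_L'(z)$.
Thus, $\RR$ and $[\dx,\RR]$ have kernels $V_L'(z)B$ and $V_L'(z)(\dx+\partial_y)B$. By \eqref{kernel}
and Schur's test, $\RR$ has norm $O(d^{-\be})$ on $L^2$ and on $H^1$, and the first claim follows by
interpolation.

With $\Delta_zf(x)=f(x)-f(x-z)$, we have
\[
[\Ld,h_i]f=f\cdot\text{p.v.}\!\int V_L(z)\Delta_zh_i\,dz-\int V_L(z)\Delta_zh_i\,\Delta_zf\,dz.
\]
The first integral is $O(d^{-\frac12-\al})$, since $V_L$ is even. For the second, we use the
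Cauchy-Schwarz inequality with $\int|V_L||\Delta_zh_i|^2dz\les d^{-\be}$ and
$\iint|V_L||\Delta_zf|^2dzdx\les\|f\|^2$.
\end{proof}

\section{Particle dynamics}\label{SEC:3}

This section is devoted to Theorem~\ref{THM:2}. Subsection~\ref{SUB:fin} treats bounded intervals of
slow time in both geometries, and Subsection~\ref{SUB:long} treats unbounded intervals on the line.

\subsection{Proof of Theorem \ref{THM:2}\,(i)}\label{SUB:fin}

Fix $N\ge1$, $0<\rho\le\frac1{20}$, and $K\ge1$. Let $\chi\in C_c^\infty((-1,1);[0,1])$ be even and
equal to $1$ near $0$, and set
\[
\tQ=\chi\big(\tfrac{\cdot}{\rho L}\big)Q,\qquad\tZ=\chi\big(\tfrac{\cdot}{\rho L}\big)Z,\qquad
\widetilde\mu=\jb{\tZ,\tQ}=\mu+o(1).
\]
On the line, $\tQ-Q$ is $O(L^{\frac12-\be})$ in $L^2$ and is bounded in every $H^m$, so it is $o(\nu)$
in $H^2$. Also, $\tZ\to Z$ in $H^2$. Together with \eqref{compare} and the decay of $Q$ and $Q'$, this
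gives, on $\M_L$,
\begin{align}
\|S'(\tQ)\|_{L^2}=o(\nu),\qquad\|S''(\tQ)\tZ+\tQ\|_{L^2}=o(1),\qquad
\|Q_{1+\nu p}-\tQ-\nu p\tZ\|=o(\nu)
\label{approx}
\end{align}
for bounded $p$. By \eqref{Psi}, the last estimate also holds for $\Psi_p$ on the line.

Given points $x_1,\dots,x_N\in\M_L$, we write $\tQ_j=\tQ(\cdot-x_j)$ and $\tZ_j=\tZ(\cdot-x_j)$. We say
that a smooth solution $v$ to \eqref{veq} is a \emph{train} on a time interval if
\begin{align}
\begin{gathered}
v=R+w,\qquad R=\sum_{j=1}^N\tQ_j,\qquad\jb{w,\tQ_j'}=0,\\
\|w\|\le K\nu,\qquad\dist(x_i,x_j)\ge10\rho L\quad(i\ne j),
\end{gathered}
\label{train}
\end{align}
for some $C^1$ functions $x_j(t)$. The Jacobian of the orthogonality conditions with respect to
$(x_j)$ is $\|Q'\|_{L^2}^2\mathrm{Id}+o(1)$. Hence, these conditions determine the $x_j$ locally as
smooth functions of $v$, and a train can be continued as long as the inequalities in \eqref{train} are
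strict. We define
\[
Y_j=\frac{x_j}L,\qquad p_j=\frac{\jb{w,\tQ_j}}{\nu\widetilde\mu},\qquad e=w-\nu\sum_{j=1}^Np_j\tZ_j,
\qquad\eta=\frac{\|e\|}\nu.
\]
By parity, $e$ is orthogonal to each $\tQ_j$ and $\tQ_j'$. In what follows, all $O(\cdot)$ and
$o(\cdot)$ terms are uniform over trains with given $N$, $\rho$, and $K$.

\begin{lemma}\label{LEM:mod}
Let $v$ be a train for $\tau_1\le\tau\le\tau_2$. Then,
\begin{align}
\eta(\tau_2)^2&\les\eta(\tau_1)^2+\big|H(Y,p)(\tau_2)-H(Y,p)(\tau_1)\big|+o(1),
\label{mod1}\\
\dot Y&=p+O(\eta)+o(1).
\label{mod2}
\end{align}
If $\tau_2-\tau_1$ is bounded independently of $L$, then we also have
\begin{align}
Y(\tau_2)-Y(\tau_1)&=\int_{\tau_1}^{\tau_2}p\,d\tau+o(1),
\label{mod3}\\
p(\tau_2)-p(\tau_1)&=\int_{\tau_1}^{\tau_2}\big(F(Y)+O(\eta^2)\big)d\tau+o(1).
\label{mod4}
\end{align}
\end{lemma}

The point is that \eqref{mod3} and \eqref{mod4} contain no term linear in $\eta$. We deduce
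Theorem~\ref{THM:2}\,(i) first and prove the lemma afterwards.

\begin{proof}[Proof of Theorem \ref{THM:2}\,(i)]
By symmetry, it suffices to consider $\tau\ge0$. Choose $\rho$ so that the $X_j$ always stay $20\rho$
apart. Choose $K$ so that $|p-\dot X|+\eta\le2$ implies $\|w\|\le\frac12K\nu$. Set
\[
\mathcal E=|Y-X|+|p-\dot X|+\eta^2.
\]
By \eqref{approx} and parity, the points $LX_j(0)$ satisfy the orthogonality conditions at $\tau=0$ up
to $o(\nu)$. Hence, $v$ is a train at $\tau=0$, with $x_j=LX_j(0)+o(\nu)$ and $\mathcal E(0)=o(1)$. It
remains a train as long as $\mathcal E\le\rho$. In this region, $H$ is Lipschitz. Since $H(X,\dot X)$
is constant, \eqref{mod1} gives $\eta^2\les|Y-X|+|p-\dot X|+o(1)$. Then, by \eqref{mod3},
\eqref{mod4}, and \eqref{Newton},
\[
\mathcal E(\tau)\les\int_0^\tau\mathcal E(\tau')\,d\tau'+o(1),\qquad0\le\tau\le T.
\]
Gronwall's inequality and a continuity argument yield $\sup_{[0,T]}\mathcal E=o(1)$. In view of
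\eqref{approx}, this proves \eqref{conv}. When $\al=1$, we have
$\|f\|_{L^2}\le c^{-\frac12}\|f\|_{(c)}$, and $Q_c\to2\pi\boldsymbol\dl_0$ in $H^s$ for $s<-\frac12$.
This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LEM:mod}]
{\bf Step 1: energy.}
We first show that, for some $c_1>0$ and all large $L$,
\begin{align}
\jb{S''(R)f,f}\ge c_1\|f\|^2-C\sum_{j=1}^N\big(\jb{f,\tQ_j}^2+\jb{f,\tQ_j'}^2\big).
\label{coer}
\end{align}
Take a smooth partition $\sum_{j=0}^N\zeta_j^2=1$ with $|\zeta_j'|\les L^{-1}$ such that, for $j\ge1$,
$\zeta_j$ equals $1$ on $\supp\tQ_j$ and is supported within distance $2\rho L$ of $x_j$. By Schur's
test,
\[
\sum_{j=0}^N\|\zeta_jf\|^2-\|f\|^2
=\frac{\kk_\al}2\sum_{j=0}^N\int_{\M_L}\!\int_\R\frac{(\zeta_j(x)-\zeta_j(y))^2}{|x-y|^\be}f(x)f(y)\,dydx
=O(L^{-\al})\|f\|_{L^2}^2.
\]
Let $f_j=(\zeta_jf)(\cdot+x_j)$, regarded as a compactly supported function on $\R$. Using
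\eqref{compare} and $\|k_L\|_{L^1}=o(1)$, we obtain
\[
\jb{S''(R)f,f}=\|\zeta_0f\|^2+\sum_{j=1}^N\jb{\LL f_j,f_j}+o(1)\|f\|_{L^2}^2.
\]
Thus, \eqref{coer} follows from \eqref{coer0}.

The supports of the $\tQ_j$ are disjoint. Hence, $S'(R)=\sum_jS'(\tQ_j)$, and \eqref{approx} gives
\[
S(v)=S(R)+\frac12\jb{S''(R)w,w}+o(\nu^2)
=S(R)-\frac\mu2\nu^2|p|^2+\frac12\jb{S''(R)e,e}+o(\nu^2).
\]
Moreover, $S(R)=NS(\tQ)+\sum_{i<j}\jb{\Ld\tQ_i,\tQ_j}$. Since $\int\tQ=M+o(1)$ and
$\int|y|\tQ(y)dy=o(L)$, we have
\begin{align}
\begin{split}
\jb{\Ld\tQ_i,\tQ_j}&=-\nu^2\iint V_\M\Big(Y_i-Y_j+\frac{y-y'}L\Big)\tQ(y)\tQ(y')\,dydy'\\
&=-\nu^2M^2V_\M(Y_i-Y_j)+o(\nu^2).
\end{split}
\label{inter}
\end{align}
Recalling that $\mu\gamma=M^2$, we arrive at
\[
S(v)=NS(\tQ)-\mu\nu^2H(Y,p)+\frac12\jb{S''(R)e,e}+o(\nu^2).
\]
Then, \eqref{mod1} follows from the conservation of $S$ and \eqref{coer}.

\smallskip
\noi
{\bf Step 2: positions.}
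By \eqref{approx}, we have $S'(v)=-\nu\sum_ip_i\tQ_i+S''(R)e+o(\nu)$, with the error measured in
$L^2$. Let $\psi$ be bounded in $H^3$ and supported in $[-\rho L,\rho L]$, and let
$\psi_j=\psi(\cdot-x_j)$. Since $\dt w=\sum_i(\dt x_i)\tQ_i'+\dx S'(v)$, we get
\begin{align}
\frac d{dt}\jb{w,\psi_j}=(\dt x_j-\nu p_j)\jb{\tQ',\psi}-\jb{e,S''(R)\psi_j'}
-(\dt x_j)\jb{w,\psi_j'}+o(\nu).
\label{test}
\end{align}
For $\psi=\tQ'$, the left-hand side vanishes. As $\dt x_j=\nu\dot Y_j$, this gives \eqref{mod2}.

Next, fix a small $\theta>0$. Derivatives of test functions are dense in $H^2(\R)$, so we may choose
$\psi\in C_c^\infty(\R)$, independent of $L$, with $\|\psi'-Z\|_{H^2}\le\theta$. Then, $\jb{\tQ',\psi}$
is independent of time and equals $-\mu+O(\theta)+o(1)$. By \eqref{approx} and $\jb{e,\tQ_j}=0$, we
have $\jb{e,S''(R)\psi_j'}=O(\theta\nu)+o(\nu)$. We integrate \eqref{test} over a $t$-interval of
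length $O(L/\nu)$ and divide by $L$. Since $\jb{w,\psi_j}=O_\theta(\nu)$, we obtain \eqref{mod3} with an
error $O(\theta)+o(1)$. As $\theta$ is arbitrary, \eqref{mod3} follows.

\smallskip
\noi
{\bf Step 3: forces.}
We prove a formula which will be used again later. Let $\phi$ be as in Lemma~\ref{LEM:comm} with
$d=d(t)\ges L$. Suppose that
\[
\dist(\supp h_i,\supp R)\ges d,\qquad|\dt\phi|\les\nu(h_1^2+h_2^2),
\]
and that, for some set of indices $J$, we have $\phi=\mathbf 1_{j\in J}$ on $\supp\tQ_j$. Then,
\begin{align}
P_\phi(v)=|J|P(\tQ)+\nu\widetilde\mu\sum_{j\in J}p_j+O(\nu^2).
\label{Pval}
\end{align}
We claim that
\begin{align}
\frac d{dt}P_\phi(v)=\frac{\mu\nu^2}L\sum_{j\in J}F_j(Y)+O\big(\|h_1w\|^2+\|h_2w\|^2\big)
+o(L^{-1}d^{-\be}).
\label{force}
\end{align}

Since $h_iR=0$, we have
\[
A_\phi R(x)=\RR R(x)=\int_\R V_L'(x-y)\big(\phi(x)-\phi(y)\big)R(y)\,dy,
\]
and the integrand vanishes unless $|x-y|\ges d$. Hence,
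\begin{align}
\|A_\phi R\|_{H^1}\les d^{-\be-\frac12}.
\label{AR}
\end{align}
Arguing as in \eqref{inter}, and noting that the forces between particles in $J$ cancel, we also
obtain
\begin{align*}
-\frac12\jb{A_\phi R,R}
&=-\frac{\nu^2}L\sum_{j\in J}\sum_{i\notin J}\iint V_\M'\Big(Y_j-Y_i+\frac{y-y'}L\Big)
\tQ(y)\tQ(y')\,dydy'\\
&=\frac{\mu\nu^2}L\sum_{j\in J}F_j(Y)+o(d^{-\be-1}).
\end{align*}
The main term here is $O(d^{-\be-1})$. By Lemma~\ref{LEM:comm}, \eqref{AR}, and
$|\int h_i^2w^3|\le\|w\|_{L^2}\|h_iw\|_{L^4}^2$, the remaining terms in \eqref{fluxP} are bounded by a
constant times
\[
\|h_1w\|^2+\|h_2w\|^2+\nu d^{-\be-\frac12}+\nu^2d^{-\be}.
\]
Since $d\ges L$, we have
\begin{align}
\nu d^{-\be-\frac12}+\nu^2d^{-\be}\les L^{-1-\frac\al2}d^{-\be},
\label{small}
\end{align}
and \eqref{force} follows.

Now take $\phi=\zeta((x-x_j)/L)$, where $\zeta$ equals $1$ on $[-2\rho,2\rho]$, vanishes outside
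$[-3\rho,3\rho]$, and $\zeta'$ is the difference of the squares of two smooth functions supported in
$\{2\rho\le|x|\le3\rho\}$. The hypotheses above hold with $d=L$ and $J=\{j\}$, by \eqref{mod2}.
Moreover, $\|h_iw\|=\|h_ie\|\les L^{-\frac12}\nu\eta$. Since $L^{-1-\be}=\nu^2/L$, integrating
\eqref{force} and using \eqref{Pval} gives \eqref{mod4}.
\end{proof}

\subsection{Proof of Theorem \ref{THM:2}\,(ii)}\label{SUB:long}

Let $\M=\R$. We order the waves so that $x_1<\dots<x_N$, and we denote the gaps by
\[
g_j=Y_j-Y_{j-1}\quad(2\le j\le N),\qquad g=\min_jg_j.
\]
The next proposition controls distant waves for arbitrarily long times, whether they approach or
separate. Part (ii) is needed only in Section~\ref{SEC:4}.

\begin{proposition}\label{PROP:long}
Given $\s>0$, and $K$ large depending on $\s$, there exists $T_0\ge1$ with the following property. Let
$q\in\R^N$ satisfy $|q|\le\s^{-1}$ and $|q_j-q_{j-1}|\ge\s$. Let $v$ be a train at a time $\tau_0$,
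possibly depending on $L$, with $g(\tau_0)>T_0$ and $|p(\tau_0)-q|+\eta(\tau_0)=o(1)$.

\smallskip
\noi
{\rm(i)} For large $L$, the solution $v$ remains a train for $\tau\ge\tau_0$ as long as $g\ge T_0$.
Uniformly on this interval, we have
\begin{align}
|\dot g_j-(q_j-q_{j-1})|\le\frac\s2,\qquad
p(\tau)=q+\int_{\tau_0}^\tau F(Y)\,d\tau'+o(1),\qquad\eta=o(1).
\label{long}
\end{align}

\noi
{\rm(ii)} Suppose in addition that $q_1>\dots>q_N$ and that $v=\sum_j\Psi_{q_j}(\cdot-y_j)$ at time
$\tau_0$, where $y_1<\dots<y_N$. For each fixed large $L$, there is a non-increasing function
$\varpi_L$, independent of the $y_j$ and tending to $0$ at infinity, such that on the same interval
\[
\Big\|v-\sum_{j=1}^N\Psi_{q_j}(\cdot-x_j)\Big\|\le\varpi_L(g).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{THM:2}\,(ii)]
We again consider only $\tau\ge0$. The particles keep their order, so $p_1^+<\dots<p_N^+$. Fix $\s$
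such that $q=\dot X(T)$ is admissible in Proposition~\ref{PROP:long} for all large $T$. By the proof of
part (i), the proposition applies with $\tau_0=T$ when $T$ is large. The gaps then increase at rate at
least $\s/2$, so \eqref{long} holds for all $\tau\ge T$. Both $F(Y)$ and $F(X)$ are $O(\tau^{-\be-1})$
there. Hence,
\[
\sup_{\tau\ge0}\big(|p-\dot X|+\eta\big)\les T^{-\be}+o(1).
\]
Letting $L\to\infty$ and then $T\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:long}]
(i) Take $K$ so that $|p-q|+\eta\le1$ implies $\|w\|\le\frac12K\nu$. By \eqref{mod2}, there is
$0<\s_1\le1$ such that the first bound in \eqref{long} holds for large $L$ as long as
\begin{align}
|p-q|+\eta\le\s_1.
\label{boot}
\end{align}
We work on an interval on which \eqref{boot} holds and $g\ge T_0$. Each gap is monotone there, with
$|\dot g_j|\ge\s/2$. Thus, with $d_j=Lg_j$,
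\begin{align}
\int L^{-1}d_j^{-\be}dt=\nu\int g_j^{-\be}d\tau\les\nu\,(\min g_j)^{-\al},\qquad
\int|F(Y)|\,d\tau\les T_0^{-\be}.
\label{integ}
\end{align}

Fix $\psi\in C_c^\infty((\frac13,\frac23))$ with $\int\psi^2=1$. For $2\le j\le N$, set
\[
h=d_j^{-\frac12}\psi\Big(\frac{x-x_{j-1}}{d_j}\Big),\qquad\phi_j(t,x)=\int_{-\infty}^xh(t,y)^2dy.
\]
Then, $\dt\phi_j=-bh^2$, where $b$ is affine in $x$ and $|b|\les\nu$ on $\supp h$. Hence,
\eqref{Pval}--\eqref{AR} apply to $\phi=\phi_j$, with $h_1=h$, $h_2=0$, $d=d_j$, and $J=\{i:i\ge j\}$.
We also set $\phi_1=1$.

We claim that
\begin{align}
\frac d{dt}S_{\phi_j}(v)\le-\frac14\|hw\|_{H^\al}^2+o(L^{-1}d_j^{-\be}).
\label{mono}
\end{align}
Let $f=hv=hw$ and $G=[\Ld,h]v=[\Ld,h]w-h\Ld R$. By Lemma~\ref{LEM:comm} and \eqref{kernel},
\[
\|G\|_{L^2}\les\nu d_j^{-\frac\be2}+d_j^{-\be}\les\nu d_j^{-\frac\be2}.
\]
Since $h\Ld v=\Ld f-G$, the identity \eqref{fluxS} becomes
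\begin{align*}
\frac d{dt}S_{\phi_j}(v)&=-\frac12\jb{\Gamma f-wf,\Ld f-wf-G}-\frac12\jb{\RR v,S'(v)}\\
&\quad-\frac12\jb{bf,\Ld f-G}+\frac13\int bwf^2dx.
\end{align*}
We have $\jb{\Gamma f,\Ld f}\ge(1-o(1))\|f\|_{H^\al}^2$ and
$\|wf\|_{L^2}+\|bf\|_{L^2}\les\nu\|f\|_{H^\al}$. Moreover, $\|S'(v)\|_{H^{-\al/2}}\les\nu$, while
$\|\RR v\|\les d_j^{-\be-\frac12}+\nu d_j^{-\be}$ by \eqref{AR} and Lemma~\ref{LEM:comm}. Then,
\eqref{mono} follows from Young's inequality and \eqref{small}.

The gradient of $S_\phi$ is
\begin{align}
S_\phi'(v)=\tfrac12\big(\Ld(\phi v)+\phi\Ld v\big)-\phi v^2.
\label{grad}
\end{align}
In particular, $S_{\phi_j}'(R)=\frac12S'(\phi_jR)+\frac12\phi_jS'(R)$ is $o(\nu)$ in $L^2$. Together
with \eqref{inter}, this shows that $S_{\phi_j}(v)=|J|S(\tQ)+O(\nu^2)$. Integrating \eqref{mono} and
using \eqref{integ}, we deduce the local smoothing estimate
\[
\int\|hw\|_{H^\al}^2dt=o(\nu).
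\]
We insert this into \eqref{force} and use \eqref{Pval}. For $j=1$, we use the conservation of $P$
instead. Taking differences in $j$, we obtain the second assertion in \eqref{long}, namely,
\[
p=\bar p+o(1),\qquad\text{where }\ \bar p(\tau)=q+\int_{\tau_0}^\tau F(Y)\,d\tau'.
\]

Next, we have $\frac d{d\tau}H(Y,\bar p)=F(Y)\cdot(\bar p-\dot Y)$. Split the $\tau$-interval into unit
intervals $I$ and at most one shorter interval. By \eqref{mod3}, on each of them $\bar p-\dot Y$ is the
derivative of a function of size $o(1)$. After integration by parts, $I$ therefore contributes
$o(1)\sup_Ig^{-\be-1}$. These suprema have a bounded sum, since each gap is monotone with
$|\dot g_j|\ge\s/2$. Thus, $H(Y,p)$ is constant up to $o(1)$, and \eqref{mod1} gives $\eta=o(1)$.

By \eqref{integ}, we have shown that $|p-q|+\eta\les T_0^{-\be}+o(1)$. For large $T_0$, this improves
\eqref{boot}, and a continuity argument proves (i).

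\smallskip
\noi
(ii) We write $\varpi$ for any quantity which, for fixed $L$, tends to $0$ as $g(\tau)\to\infty$,
uniformly in the $y_j$. Implicit constants remain independent of $L$. Note that the gaps are now
decreasing. Set
\[
\Psi^j=\Psi_{q_j}(\cdot-x_j),\qquad z=v-\sum_j\Psi^j,\qquad a_j=\jb{z,\Psi^j}.
\]
Then, $\|z\|\les\nu$, and $\jb{z,\tQ_j'}=\varpi$ by parity. From \eqref{grad} and
$S'(\Psi^i)=-\nu q_i\Psi^i$, we have, for $1\le j\le N$,
\begin{align*}
P_{\phi_j}(v)&=\sum_{i\ge j}\big(P(\Psi_{q_i})+a_i\big)+O(\|z\|^2)+\varpi,\\
S_{\phi_j}(v)&=\sum_{i\ge j}\big(S(\Psi_{q_i})-\nu q_ia_i\big)+O(\|z\|^2)+\varpi.
\end{align*}
At time $\tau_0$, we have $|x_j-y_j|\le1$, so the same formulas hold with the terms containing $a_i$ and
$z$ omitted.

By \eqref{force} and \eqref{mono}, there is $\ld>0$, independent of $L$, such that
\[
\frac d{dt}\big(S_{\phi_j}(v)\pm\ld P_{\phi_j}(v)\big)\le CL^{-1}d_j^{-\be}
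\]
for both signs and $j\ge2$. By \eqref{integ}, these quantities increase by at most $\varpi$ between
$\tau_0$ and $\tau$. For $j=1$, they are conserved. It follows that
\[
\ld\Big|\sum_{i\ge j}a_i\Big|\les\nu|a|+\|z\|^2+\varpi,\qquad1\le j\le N,
\]
and hence $|a|\les\|z\|^2+\varpi$ for large $L$. Since $\|\Psi^j-\tQ_j\|_{H^\al}\les\nu$, the
conservation of $S$ gives
\[
\frac12\jb{S''(R)z,z}=\nu\sum_jq_ja_j+O(\nu\|z\|^2)+\varpi,
\]
and we also have $\jb{z,\tQ_j}=a_j+O(\nu\|z\|)$. Then, \eqref{coer} yields
$\|z\|^2\les\nu\|z\|^2+\varpi$. Thus, $\|z\|=\varpi$ for large $L$.
\end{proof}

\section{Inelastic collisions}\label{SEC:4}

In this section, $\M=\R$ and $N=3$. In Subsection~\ref{SUB:ode}, we determine the potentials for which
three particles always recover their velocities. In Subsection~\ref{SUB:pf}, we transfer the result
to \eqref{EQ}.

\subsection{The three-body problem}\label{SUB:ode}

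\begin{proposition}\label{PROP:ode}
Suppose that $(\al,V)\ne(1,V_\dl)$ for all $0<\dl\le\infty$. Then, \eqref{Newton} with $N=3$ has a
scattering solution such that $\{p_1^-,p_2^-,p_3^-\}\ne\{p_1^+,p_2^+,p_3^+\}$.
\end{proposition}

\begin{proof}
Write $U=V/\kk_\al=|x|^{-\be}+W$, where $W=-k/\kk_\al$. By rescaling time, it suffices to find such a
solution to
\begin{align}
\ddot X_j=-\eps\sum_{i\ne j}U'(X_j-X_i)
\label{ode}
\end{align}
for some $\eps>0$. We use the following consequence of a continuity argument, in both time
directions.

\smallskip
\noi
(E) Suppose that $|\eps U'(x)|\le A|x|^{-\be-1}$. If, at some time, both gaps are at least $G$ and
increase at rate at least $\s$, where $AG^{-\be}\ll\s^2$, then they keep increasing at rate at least
$\s/2$. The velocities then converge, and they change by only $O(AG^{-\be}/\s)$.

\smallskip
\noi
$\bullet$ {\bf Case 1:} $\al=1$. Let
\[
I=\frac13\sum_j\dot X_j^3+\eps\sum_{i<j}(\dot X_i+\dot X_j)U(X_i-X_j).
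\]
In $\dot I$, the terms containing velocities cancel. We find that $\dot I=\eps^2\DD(X)$, where
\[
\DD(X)=\sum_{i<j}U(X_i-X_j)\big(U'(X_l-X_i)+U'(X_l-X_j)\big)
\]
and $l$ denotes the third index. The function $\DD$ is invariant under permutations and translations.
We regard it as a function on the plane $\Pi=\{X_1+X_2+X_3=0\}$, defined and continuous away from the
three lines $\{X_i=X_j\}$.

We first show that
\begin{align}
|\DD(X)|\les\jb{X}^{-3},\qquad X\in\Pi.
\label{Dbd}
\end{align}
Let $a=X_1-X_2$ and $b=X_2-X_3$, and set
\[
E_f(a,b)=\frac2{a^3}\Big(f(a+b)-f(b)-\frac a2\big(f'(a+b)+f'(b)\big)\Big).
\]
If $f$ is smooth between $b$ and $a+b$, then $E_f(a,b)=-\frac16f'''(\xi)$ for some $\xi$ in between.
Regrouping the terms, we have
\begin{align}
\begin{split}
\DD&=E_U(a,b)-W'(a)\big(U(a+b)-U(b)\big)-W(a)\big(U'(a+b)+U'(b)\big)\\
&\quad+U'(b)U(a+b)+U'(a+b)U(b).
\end{split}
\label{Dform}
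\end{align}
Suppose that $|X|\ge1$. By symmetry, we may assume that $|a|$ is the smallest of the three distances.
Then, every point between $b$ and $a+b$ has modulus $\sim|X|$, and \eqref{Dbd} follows from
\eqref{Dform}. For $|X|\le1$, we use that $\DD$ is quadratic in $U=x^{-2}+W$. The part quadratic in $W$
is bounded. The mixed part is the cyclic sum of $E_W(a,b)$, which is also bounded. The part quadratic
in $x^{-2}$ vanishes, by the identity
\[
a(b^3-d^3)+b(d^3-a^3)+d(a^3-b^3)=(a-b)(b-d)(d-a)(a+b+d)
\]
with $d=-a-b$. This proves \eqref{Dbd}.

Next, we show that $\DD\not\equiv0$. Otherwise, letting $a\to0$ in \eqref{Dform}, we obtain
$U'''=12UU'+4mU'$ on $(0,\infty)$, where $m=-3W(0)$. Since $U$ and its derivatives vanish at infinity,
\[
U''=6U^2+4mU\qquad\text{and}\qquad(U')^2=4U^2(U+m).
\]
At a zero of $U$, we would have $U'=0$ and hence $U\equiv0$. Thus, $U>0$, and letting $x\to\infty$
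shows that $m\ge0$. Integrating $U'=-2U\sqrt{U+m}$ with $U(0+)=\infty$, we find that
$U=m\sinh^{-2}(\sqrt mx)$ if $m>0$ and $U=x^{-2}$ if $m=0$. Since $\kk_1=\frac1\pi$, this means that
$V=V_\dl$ with $\sqrt m=\frac\pi{2\dl}$, which is excluded.

Thus, $\DD$ is a non-zero element of $L^1(\Pi)$. By the Fourier slice theorem, its integral is non-zero
over a set of lines of positive measure. We can therefore choose a line $\ell(\tau)=y+\tau p$ in $\Pi$
which avoids the origin, for which $p$ has distinct components, and such that
\[
\int_\R\DD(\ell(\tau))\,d\tau\ne0.
\]
The components of $\ell$ cross in pairs at three distinct times, all in some interval $(-T,T)$. Let
$\ell^*(\tau)$ be the increasing rearrangement of $\ell(\tau)$. Let $X^\eps$ solve \eqref{ode} with the
same position and velocity as $\ell^*$ at time $-T$.

We claim that $X^\eps\to\ell^*$ locally uniformly as $\eps\to0$, with convergence of the velocities
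away from the crossing times. Between crossings, the accelerations are $O(\eps)$, so it is enough to
examine one crossing, say of the first two particles. The velocities are bounded by conservation of
energy. As long as the third particle stays at distance $\ges1$, the quantities $X_1^\eps+X_2^\eps$ and
$X_3^\eps$ have accelerations $O(\eps)$, and $r=X_2^\eps-X_1^\eps$ satisfies
$\ddot r=4\eps r^{-3}+O(\eps)$. Hence,
\[
\frac d{d\tau}\big(\dot r^2+4\eps r^{-2}\big)=O(\eps)\qquad\text{and}\qquad
\frac{d^2}{d\tau^2}r^2=2\big(\dot r^2+4\eps r^{-2}\big)+O(\eps).
\]
It follows that $r^2\to(\ell_2^*-\ell_1^*)^2$ in $C^1$ near the crossing time. In particular, the third
particle does stay away, and the claim follows.

By (E), applied at times $\pm T$, the solution $X^\eps$ scatters for small $\eps$, and
$|X^\eps(\tau)|\ges|\tau|$ for $|\tau|\ge T$, uniformly in $\eps$. By \eqref{Dbd}, the dominated
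convergence theorem, and $\DD(\ell^*)=\DD(\ell)$, we conclude that
\[
\frac1{3\eps^2}\sum_j\big((p_j^+)^3-(p_j^-)^3\big)=\int_\R\DD(X^\eps(\tau))\,d\tau
\longrightarrow\int_\R\DD(\ell(\tau))\,d\tau\ne0.
\]
This settles Case 1.

\smallskip
\noi
$\bullet$ {\bf Case 2:} $1<\al<2$. We take $\eps=1$ and consider solutions with $X_1<X_2<X_3$ which are
at rest at $\tau=0$. They are even in $\tau$, so $p^-=-p^+$. If such a solution scatters, then
$p_2^\pm$ is the median of the components of $p^\pm$. Thus, it suffices to find a scattering solution
with $p_2^+\ne0$.

Suppose first that $W=0$. Let $r_0^\be=2+2^{-\be}$, and let $X^s$ start at rest from
$(-r_0-s,2s,r_0-s)$. Then, $X^0=(-r,0,r)$, where
\[
\ddot r=\tfrac\be2r_0^\be r^{-\be-1},\qquad\dot r^2=1-(r_0/r)^\be.
\]
By (E), $X^s$ scatters for small $s$, with gaps $\ges\jb\tau$. The coefficients of the linearized
equation are then $O(\jb\tau^{-\be-2})$, so $|\partial_sX^s|\les\jb\tau$, and we may differentiate
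$p_2^+(s)=\int_0^\infty\ddot X_2^s\,d\tau$ under the integral sign. By reflection symmetry and
conservation of momentum, $\partial_sX^s|_{s=0}=(-y,2y,-y)$, where
\begin{align}
\ddot y=-3\be(\be+1)r^{-\be-2}y,\qquad y(0)=1,\quad\dot y(0)=0.
\label{Jacobi}
\end{align}
We have $p_2^+(0)=0$ and $\partial_sp_2^+(0)=2\dot y(\infty)$. If $\dot y(\infty)=0$, then
\eqref{Jacobi} gives $|\dot y|\les\jb\tau^{-\be}$, and $y$ is bounded. It is therefore enough to show
that $y$ is unbounded.

In the variable $\xi=\dot r\in(-1,1)$, the equation \eqref{Jacobi} becomes
\[
\frac\be2(1-\xi^2)y_{\xi\xi}-(\be+1)\xi y_\xi+\ld y=0,\qquad\ld=\frac{6(\be+1)}{2+2^{-\be}}.
\]
Hence, $y=\sum_{n\text{ even}}y_n\xi^n$, where $y_0=1$ and
\[
\frac\be2(n+1)(n+2)y_{n+2}=(\ld_n-\ld)y_n,\qquad\ld_n=\frac\be2n(n+1)+n.
\]
Since $\be>2$, we have
\[
\ld-\ld_2=\frac{2^{\be+1}-3\be-2}{2^{\be+1}+1}>0\qquad\text{and}\qquad\ld<3\be+3<\ld_4.
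\]
Thus, the series does not terminate. As $y_{n+2}/y_n=1-(2-\frac2\be)n^{-1}+O(n^{-2})$, the sequence
$n^{1-1/\be}y_n$, $n$ even, has a non-zero limit. Therefore, $|y|\to\infty$ as $\xi\to1$. We fix a small
$s$ with $p_2^+(s)\ne0$.

For general $W$, we substitute $X(\tau)=\varrho\widetilde X(\varrho^{-1-\frac\be2}\tau)$ with
$\varrho>0$ small. This replaces $W$ by $\varrho^\be W(\varrho\,\cdot)$, whose derivative is
$O(\min(\varrho^{\be+1},|x|^{-\be-1}))$. Let $\widetilde X$ have the same initial data as $X^s$. By
continuous dependence on bounded intervals and (E), $\widetilde X$ scatters for small $\varrho$, and its
asymptotic velocities converge to those of $X^s$ as $\varrho\to0$. This settles Case 2.
\end{proof}

\subsection{Proof of Theorem \ref{THM:1}}\label{SUB:pf}

Let $X$, with $X_1<X_2<X_3$, be given by Proposition~\ref{PROP:ode}. Then, $p_1^->p_2^->p_3^-$ and
$p_1^+<p_2^+<p_3^+$. Fix $\rho$ as in Subsection~\ref{SUB:fin}. Fix $\s$ such that $q=p^-$ is admissible
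in Proposition~\ref{PROP:long}, and take $K$ large. Let $T$ be a large constant, independent of $L$, such
that the gaps of $X(\tau)$ are at least $\frac\s2|\tau|\ge4T_0$ for $\tau\le-T$. We denote the gaps of
$X(-T)$ by $G_2$ and $G_3$.

\smallskip
\noi
{\bf Step 1: aiming the incoming waves.}
Let $n\ge L$ be an integer. For $\frac12G_2\le a\le n-\frac12G_3$, consider the solution to \eqref{veq}
with initial data
\[
\Psi_{q_1}+\Psi_{q_2}(\cdot-La)+\Psi_{q_3}(\cdot-Ln).
\]
By \eqref{Psi}, Proposition~\ref{PROP:long} applies for large $L$, uniformly in $n$ and $a$. Let
$\tau_*(a)\ge0$ be the first time at which $\min(g_2/G_2,g_3/G_3)\le1$. Both gaps decrease at rate at
least $\s/2$ up to and slightly beyond this time. Hence, $\tau_*$ is finite, and it is continuous in $a$
by continuous dependence on the data.

At the two endpoints of the range of $a$, we have $\tau_*=0$, and $g_2/G_2-g_3/G_3$ takes opposite
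signs. Thus, for some $a$, the two ratios agree at time $\tau_*(a)$. Since $g_2+g_3=n+o(1)$ initially,
we must have $\tau_*(a)>0$, so both ratios equal $1$. As the gaps change at a bounded rate,
$\tau_*(a)\ges n$.

After translating in space and time, we obtain a solution $v_{L,n}$ such that $Y(-T)=X(-T)$, and which is
an exact sum of the three solitary waves at a time $\tau_0$ with $-T-\tau_0\ges n$. By
Proposition~\ref{PROP:long}, for $\tau_0\le\tau\le-T$,
\begin{align}
g(\tau)\ge\frac\s2|\tau|\qquad\text{and}\qquad
\Big\|v_{L,n}-\sum_j\Psi_{p_j^-}(\cdot-x_j)\Big\|\le\varpi_L\Big(\frac\s2|\tau|\Big).
\label{in}
\end{align}

\smallskip
\noi
{\bf Step 2: passing through the collision.}
We show that $p(-T)\to\dot X(-T)$ as $L\to\infty$, uniformly in $n\ge L$. Take any sequence of pairs
$(L,n)$ with $L\to\infty$. By \eqref{mod2}, along a subsequence $Y$ converges locally uniformly on
$(-\infty,-T]$ to some $\widetilde X$. By \eqref{long}, \eqref{in}, and the dominated convergence
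theorem,
\[
p(\tau)\longrightarrow p^-+\int_{-\infty}^\tau F(\widetilde X)\,d\tau'.
\]
By \eqref{mod3}, this limit is the derivative of $\widetilde X$. Thus, $\widetilde X$ solves
\eqref{Newton}, and $\Delta=\widetilde X-X$ satisfies $\Delta(-T)=0$ and $\dot\Delta(-\infty)=0$. Both
solutions have gaps at least $\frac\s2|\tau|$, so
\[
|\ddot\Delta(\tau)|\les|\tau|^{-\be-2}|\Delta(\tau)|\le|\tau|^{-\be-1}\sup|\dot\Delta|,
\]
with a constant independent of $T$. Hence, $\sup|\dot\Delta|\les T^{-\be}\sup|\dot\Delta|$. Since $T$ is
large, $\Delta=0$, and the convergence of $p(-T)$ follows.

By \eqref{long}, we also have $\eta(-T)=o(1)$. The proof of Theorem~\ref{THM:2}, started at time $-T$,
now shows that $v_{L,n}$ is a train for all $\tau\ge-T$, that $g(\tau)\ges\tau$ for large $\tau$, and
that
\begin{align}
\sup_{\tau\ge-T}\Big\|v_{L,n}-\sum_j\big(\tQ_j+\nu\dot X_j(\tau)\tZ_j\big)\Big\|=o(\nu).
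\label{out}
\end{align}
All these statements are uniform in $n\ge L$.

\smallskip
\noi
{\bf Step 3: the limit $n\to\infty$.}
Fix a large $L$. For $\tau\ge\tau_0$, the functions $v_{L,n}$ are bounded in $H^{\frac\al2}$, their time
derivatives are bounded in $H^{-3}$, and the $x_j$ are uniformly Lipschitz. Moreover,
$\tau_0\to-\infty$ as $n\to\infty$. Along a subsequence, the $x_j$ converge locally uniformly, and
$v_{L,n}$ converges to some $v$ in $C_{\rm loc}(\R;L^2_{\rm loc}(\R))$ and weakly in $H^{\frac\al2}$ at
each time. Thus, $v\in L^\infty(\R;H^{\frac\al2}(\R))$ solves \eqref{veq} in the sense of
distributions.

By weak lower semicontinuity, \eqref{in} and \eqref{out} hold for $v$, and the gaps tend to infinity
in both time directions. The bound \eqref{in} gives part (i) of the theorem. From \eqref{out} and
\eqref{Psi}, we get
\begin{align}
\limsup_{t\to+\infty}\Big\|v(t)-\sum_j\Psi_{p_j^+}(\cdot-x_j(t))\Big\|=o(\nu),
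\label{out2}
\end{align}
which is the first assertion in part (ii).

It remains to prove \eqref{defect}. Suppose that it fails for a large $L$. By \eqref{out2}, there are
$t_m\to\infty$ and $z^m\in\R^3$ such that
\[
\Big\|\sum_i\Psi_{p_i^+}(\cdot-x_i(t_m))-\sum_j\Psi_{p_j^-}(\cdot-z_j^m)\Big\|_{L^2}\le2\kk_0\nu.
\]
We may assume that each difference $z_j^m-x_i(t_m)$ converges in $[-\infty,\infty]$. Translating by
$x_i(t_m)$ and taking weak limits, we see that, for each $i$, this difference is bounded for at least one
$j$. Since the three points $x_i(t_m)$ separate, there is exactly one such $j$. For this $j$, the weak
limit gives
\[
\big|\|\Psi_{p_i^+}\|_{L^2}-\|\Psi_{p_j^-}\|_{L^2}\big|\le2\kk_0\nu.
\]
By \eqref{Psi}, we have $\|\Psi_p\|_{L^2}=M^{\frac12}+M^{-\frac12}\mu\nu p+o(\nu)$. Hence,
$|p_i^+-p_j^-|\le2\kk_0M^{\frac12}\mu^{-1}+o(1)$. On the other hand, some $p_i^+$ differs from all the
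$p_j^-$. This is a contradiction if $\kk_0$ is small, depending only on $X$ and $\al$, and $L$ is large.
Undoing the scaling in Section~\ref{SEC:2} completes the proof of Theorem~\ref{THM:1}. \qed

\end{document}
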